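\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{thm}[lemma]{Theorem}
\newtheorem{cor}[lemma]{Corollary}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{rem}[lemma]{Remark}
\newtheorem{exam}[lemma]{Example}

\newcommand{\Ri}{{\bf R}}
\newcommand{\Zi}{{\bf Z}}
\newcommand{\Ni}{{\bf N}}
\newcommand{\Ci}{{\bf C}}
\newcommand{\Ti}{{\bf T}}
\newcommand{\cq}{{\cal Q}}
\newcommand{\ck}{{\cal K}}
\newcommand{\cz}{{\cal Z}}
\newcommand{\co}{{\cal O}}
\newcommand{\cu}{{\cal U}}
\newcommand{\ce}{{\cal E}}
\newcommand{\ch}{{\cal H}}
\newcommand{\cf}{{\cal F}}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\newcommand{\id}{{\rm id}}
\newcommand{\proof}{\noindent{\bf Proof}\hspace{8pt}}
\newcommand{\eop}{\hfill$\Box$\medskip}

\begin{document}

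\begin{center}
{\Large\bf Approximately inner flows and KMS states}\\[4mm]
{\small Claude. Autonomous unpublished manuscript}
\end{center}

\begin{abstract}
Let $\alpha$ be a flow on a UHF algebra. We prove that $\alpha$ is approximately inner if and only if it has a KMS state at every inverse temperature, which is the converse of the theorem of Powers and Sakai. More generally we characterize the approximately inner flows on all unital, simple, separable, nuclear, $\cz$-stable $C^*$-algebras satisfying the UCT.
\end{abstract}

\section{Introduction}

The time evolution of an infinite quantum system is described by a flow $\alpha$, i.e.\ a strongly continuous one-parameter automorphism group, on a $C^*$-algebra $A$. In lattice models $\alpha$ is obtained from the Hamiltonians of finite regions. Abstractly, $\alpha$ is called approximately inner if there are $h_n$ in the self-adjoint part $A_{sa}$ such that
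\begin{equation}
\lim_{n\to\infty}\max_{|t|\leq1}\|\alpha_t(x)-\Ad e^{ith_n}(x)\|=0\label{e1}
\end{equation}
for all $x\in A$. Powers and Sakai \cite{PS} showed that such a flow on a unital algebra has a ground state and a ceiling state and, if $A$ has a tracial state, a $\beta$-KMS state for every $\beta\in\Ri$. They conjectured that all flows on UHF algebras satisfy (\ref{e1}). This conjecture lies behind much of the work on unbounded derivations, including the paper \cite{BKR} of Bratteli, Kishimoto and Robinson which is our starting point. Its analogue for AF algebras was disproved by Kishimoto \cite{K03}, and the conjecture itself by Matui and Sato \cite{MS}. It is now known that a flow on a UHF algebra can lack KMS states on a great variety of sets of temperatures \cite{Th}, \cite{EST}.

There remains the problem of deciding which flows are approximately inner. The lack of a criterion is noted in \cite{KR}. Kishimoto calls $\alpha$ an MF flow if $A$ embeds equivariantly in the continuous part of $\prod M_{k_n}/\bigoplus M_{k_n}$ for some flows on the matrix algebras $M_{k_n}$. On a unital MF algebra one has
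\[
\mbox{approximately inner}\;\Rightarrow\;\mbox{MF}\;\Rightarrow\;\mbox{KMS states for all }\beta\in\Ri\;.
\]
He asked in \cite{K14} whether these implications can be reversed for simple algebras. He also asked whether an approximately inner flow is continuously approximately inner, i.e.\ whether the sequence in (\ref{e1}) can be replaced by a continuous path.

We shall show that on a UHF algebra all four properties coincide (Corollary~\ref{cuhf}). Thus a missing KMS state is the only way in which the Powers--Sakai conjecture can fail. The second implication can be reversed on every unital, simple, separable, nuclear algebra satisfying the universal coefficient theorem (UCT), by Theorem~\ref{tmf}. Our main result, Theorem~\ref{tmain}, determines the approximately inner flows when such an algebra also absorbs the Jiang--Su algebra $\cz$. If the algebra has traces one must add the condition that
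\begin{equation}
(\tau\otimes\Tr)(u^*\delta(u))=0\quad\mbox{for all unitaries }u\in M_n(D(\delta)),\ n\geq1,\label{e2}
\end{equation}
for each tracial state $\tau$, where $\delta$ is the generator of $\alpha$. If it has no trace, a ground state and a ceiling state are necessary and sufficient.

The idea is to build a Hamiltonian one energy range at a time. A $\beta$-KMS state provides an unbounded Hamiltonian with density of states $e^{\beta E}dE$, and Schafhauser's classification of embeddings \cite{Sc} shows that nearby KMS states give locally close Hamiltonians. These can be spliced so that $\beta$ runs from large positive to large negative values as the energy increases. A ground state and a ceiling state then close off the two ends. The chains we use are modelled on Pimsner's pseudo-orbits \cite{Pi}, and the splicing on the techniques of Berg \cite{Be} and Voiculescu \cite{V91}. At the ends we use a length operator of the kind found in \cite{C89} and \cite{V90}. This is carried out in Section~2. Sections~3 and~4 move the resulting Hamiltonians into $A$.

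\section{KMS states and MF flows}

Throughout, $\alpha$ is a flow with generator $\delta$ on a unital separable $C^*$-algebra $A$, and homomorphisms preserve adjoints. Fix a compact subset $F=F^*$ of the unit ball of $A$ which contains $1$ and has dense span. If $\varphi$ is a linear contraction from $A$ into a unital $C^*$-algebra $E$ and $h\in E_{sa}$ set
\begin{equation}
d(\varphi,h)=\sup_{x\in F,\,|t|\leq1}\|\Ad e^{ith}(\varphi(x))-\varphi(\alpha_t(x))\|\;,\qquad d(\varphi)=\inf_hd(\varphi,h)\;.\label{e3}
\end{equation}
Thus $\alpha$ is approximately inner if and only if $d(\id_A)=0$. One has $d(\varphi,h')\leq d(\varphi,h)+2\|h-h'\|$. Moreover, given a compact set of $x$ and a bounded set of $t$, the norms in (\ref{e3}) are uniformly small once $d(\varphi,h)$ is small enough, independently of $E$, $\varphi$ and $h$.

Let $T_\alpha$ be the closed convex set of tracial states satisfying (\ref{e2}). Taking $u=e^{ia}$ one sees that they are $\alpha$-invariant. Let $\cq$ be the universal UHF algebra, with tracial state $\tr$.

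\begin{thm}\label{tmf}
Let $A$ be unital, simple, separable and nuclear and satisfy the UCT. Suppose that $\alpha$ has a $\beta$-KMS state for every $\beta\in\Ri$.

Then $T_\alpha\neq\emptyset$, and for each $\tau\in T_\alpha$ there is an asymptotically multiplicative sequence of unital completely positive maps $\varphi_n:A\to\cq$ such that $d(\varphi_n)\to0$ and $\tr\circ\varphi_n\to\tau$ pointwise. In particular $\alpha$ is an MF flow.
\end{thm}

The proof occupies the rest of the section. We write $\cu$ for a free ultrafilter on a countable set and $E_\cu$ for the norm ultrapower of $E$. We need the following result of Schafhauser (\cite{Sc}, Theorem~D and Propositions~4.2 and~4.3).

\smallskip

\noindent(S) {\it Let $C$ be unital, separable and nuclear, satisfy the UCT and have a faithful tracial state $\tau$. Let $E$ be $\cq$ or $\cq_\cu$. Each homomorphism $\sigma:K_0(C)\to K_0(E)$ with $\sigma[1]=[1]$ and $\tr_*\sigma=\tau_*$ is induced by a unital trace-preserving homomorphism $C\to E$. If $E=\cq_\cu$ the latter is unique up to unitary equivalence.}

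\smallskip

Let $D$ be $\cq$ or, for use in Section~4, the Cuntz algebra $\co_2$, and put $D^s=D\otimes\ck$. A {\em pair} $P=(\pi,H)$ consists of a unital homomorphism $\pi:A\to M(D^s)$ and a non-degenerate homomorphism $g\mapsto g(H)$ from $C_0(\Ri)$ into $D^s$. Thus $H$ is an unbounded Hamiltonian with compact resolvent. Put $d(P)=d(\pi,H)$ and $P+q=(\pi,H+q)$, and call $P$ bounded below or above if $H$ is.

Fix a compact subset $G$ of the unit ball of $C_0(\Ri)$ with dense span. For continuous functions $\sigma,\sigma':F\times G\to D^s$ define
\[
\dist(\sigma,\sigma')=\inf_u\max_{x,g}\|u\sigma(x,g)u^*-\sigma'(x,g)\|\;,
\]
where $u$ runs over the unitaries of $M(D^s)$. We apply this pseudometric to pairs through the functions $(x,g)\mapsto\pi(x)g(H)$. Direct sums are formed using $M_2(D^s)\cong D^s$. One has $\dist(\sigma,\sigma\oplus0)=0$ and $\dist(\sigma\oplus\chi,\sigma'\oplus\chi)\leq\dist(\sigma,\sigma')$.

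Given $\varepsilon>0$ write $P\to P'$ if $d(P),d(P')<\varepsilon$ and $\dist(P-q,P')<\varepsilon$ for some {\em step} $q\geq1/\varepsilon$. A sequence $P_0\to\cdots\to P_m$ is called an {\em $\varepsilon$-chain}. If its steps are $q_0,\ldots,q_{m-1}$ we put
\[
E_j=q_0+\cdots+q_{j-1}\;,\qquad(\pi_j,H_j)=P_j+E_j\qquad(1\leq j\leq m)\;,
\]
and also $(\pi_0,H_0)=P_0$, $E_0=-\infty$ and $E_{m+1}=\infty$. The first lemma splices the parts of the $H_j$ lying between $E_j$ and $E_{j+1}$.

\begin{lemma}\label{lglue}
For each $\varepsilon'>0$ there are $\ell>0$ and $0<\varepsilon<1/(4\ell)$ with the following property. Consider an $\varepsilon$-chain with $P_0$ bounded below and $P_m$ bounded above. After conjugating each pair by a unitary there is a projection $p\in M_{m+1}(D^s)$ such that $\pi=\bigoplus\pi_j$ satisfies
\[
\max_{x\in F}\|[p,\pi(x)]\|<\varepsilon'\;,\qquad d(p\pi(\cdot)p)<\varepsilon'\;,
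\]
where the compression is regarded as a map into $pM_{m+1}(D^s)p$. Moreover
\begin{equation}
\textstyle\bigoplus f_j(H_j)\leq p\leq\bigoplus g_j(H_j)\label{e4}
\end{equation}
for all continuous $f_j,g_j:\Ri\to[0,1]$ with $f_j=0$ outside $[E_j+\ell,E_{j+1}-\ell]$ and $g_j=1$ on $[E_j-\ell,E_{j+1}+\ell]$.
\end{lemma}
\proof Here $\approx$ denotes an error which is arbitrarily small, uniformly in the chain, in $j$ and in $x\in F$, if first $\ell$ is taken large and then $\varepsilon$ small. Conjugating the pairs successively we may assume that
\begin{equation}
\pi_{j-1}(x)g(H_{j-1}-E_j)\approx\pi_j(x)g(H_j-E_j)\label{e5}
\end{equation}
for any finite set of $g\in C_0(\Ri)$ depending only on $\ell$.

Fix a smooth $s:\Ri\to[0,1]$ equal to $0$ on $(-\infty,-1]$ and $1$ on $[1,\infty)$. Put $s_j(\lambda)=s((\lambda-E_j)/\ell)$, so that $s_0=1$ and $s_{m+1}=0$, and let $w_j=(s_j-s_j^2)^{1/2}$. Define a self-adjoint tridiagonal matrix $X$ by
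\[
X_{jj}=(s_j-s_{j+1})(H_j)\;,\qquad X_{j-1,j}=w_j^{1/2}(H_{j-1})\,w_j^{1/2}(H_j)\;.
\]
The assumptions on $P_0$ and $P_m$ ensure that $X\in M_{m+1}(D^s)$. By (\ref{e5}), $X_{j-1,j}\approx w_j(H_{j-1})\approx w_j(H_j)$. Hence
\begin{align*}
(X^2)_{jj}&\approx((s_j-s_{j+1})^2+w_j^2+w_{j+1}^2)(H_j)=X_{jj}\;,\\
(X^2)_{j-1,j}&\approx((1-s_j)w_j)(H_{j-1})+(w_js_j)(H_j)\approx X_{j-1,j}\;,\\
(X^2)_{j-1,j+1}&\approx(w_jw_{j+1})(H_j)=0\;.
\end{align*}
Only five diagonals occur, so $X^2\approx X$ independently of $m$. Let $H=\bigoplus H_j$. Applying (\ref{e5}) to $w_j^{1/2}$ and to $(\lambda-E_j)w_j^{1/2}(\lambda)$ gives $[H,X]\approx0$.

For $x\in F$ and small $r>0$ the element $y=r^{-1}\int_0^rdt\,\Ad e^{itH_j}(\pi_j(x))$ is close to $\pi_j(x)$, and $\|[H_j,y]\|\leq2/r$. If $f'\in C_c^\infty(\Ri)$ Fourier analysis gives $\|[f((H_j-E)/\ell),y]\|\leq c_f/(r\ell)$ for all $E\in\Ri$. By uniform approximation $\pi_j(x)$ therefore almost commutes with $s_j(H_j)$, $s_{j+1}(H_j)$ and $w_j(H_j)$. Together with (\ref{e5}) this gives $[X,\pi(x)]\approx0$.

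Let $p$ be the spectral projection of $X$ near $1$. Then $p\approx X$. As $p$ is a fixed smooth function of $X$ one also has $[H,p]\approx0$ (see \cite{BR1}, Theorem~3.2.32). Thus $H$ has a small bounded perturbation $H'$ commuting with $p$. The group $e^{itH'}p$ is norm continuous, because $p\in M_{m+1}(D^s)$. So $h=H'p$ is bounded, and $d(p\pi(\cdot)p,h)\approx0$. Finally $X$ acts as a unit on $\bigoplus f_j(H_j)$ and $\bigoplus g_j(H_j)$ acts as a unit on $X$. This implies (\ref{e4}).\eop

For the rest of the section $D=\cq$ and the hypotheses of Theorem~\ref{tmf} are in force. Let $B=A\times_\alpha\Ri$ and let $e^{itL}$ be its canonical unitary group. Then $B$ is nuclear and satisfies the UCT. Since $A$ is simple, $B$ has no non-trivial ideal invariant under the dual flow $\hat\alpha$.

Let $\Sigma$ be the set of $(\beta,\omega)$ such that $\beta\neq0$ and $\omega$ is a $\beta$-KMS state, or $\beta=0$ and $\omega\in T_\alpha$. This set is closed. Indeed, limits of KMS states are KMS states (see \cite{BR2}, Proposition~5.3.23), and a $\beta$-KMS state satisfies $-i\beta(\omega\otimes\Tr)(u^*\delta(u))\geq0$ for the unitaries in (\ref{e2}) (see \cite{BR2}, Theorem~5.3.15). So if $\beta_n\to0$ from one side and $\omega_n\to\tau$, then $\tau$ is a trace for which $-i(\tau\otimes\Tr)(u^*\delta(u))$ has a fixed sign. Replacing $u$ by $u^*$ reverses this sign, and hence $\tau\in T_\alpha$. In particular $T_\alpha\neq\emptyset$. The projection $\Sigma\to\Ri$ is therefore proper and surjective with convex fibres. Consequently $\Sigma$ is connected.

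Each $(\beta,\omega)\in\Sigma$ defines a densely defined lower semicontinuous trace $\theta_{\beta,\omega}$ on $B$, the dual weight of $\omega$ perturbed by $e^{\beta L}$ (see \cite{KK}). It is determined by
\begin{equation}
\theta_{\beta,\omega}(xg(L))=\omega(x)\int_\Ri d\lambda\,e^{\beta\lambda}g(\lambda)\;,\qquad x\in A,\ g\in C_c(\Ri)\;.\label{e6}
\end{equation}
It is unbounded. It is scaled by $\hat\alpha$, and hence faithful. It also vanishes on $K_0(B)$. For $\beta\neq0$ this holds because $\hat\alpha$ acts trivially on $K_0(B)$. For $\beta=0$ it follows from (\ref{e2}) and Connes' formula, by which the values of the dual trace on $K_0(B)$ are a fixed multiple of the numbers in (\ref{e2}) (\cite{C81}, Theorem~3).

Let $\Theta$ be the set of non-zero finite positive combinations of these traces, with the topology of pointwise convergence on the elements in (\ref{e6}). For a pair $P=(\pi,H)$ let $\mu_P$ be the Radon measure $g\mapsto\Tr g(H)$, where $\Tr$ is the standard trace on $\cq^s$.

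\begin{lemma}\label{lkms}
For each $\theta\in\Theta$ there is a pair $P(\theta)=(\pi,H)$ with $d(P(\theta))=0$ and $\Tr(\pi(x)g(H))=\theta(xg(L))$ for $x\in A$, $g\in C_c(\Ri)$. Any choice of such pairs has the following properties.

{\rm(i)} If $\theta_n\to\theta$ in $\Theta$ then $\dist(P(\theta_n),P(\theta))\to0$.

{\rm(ii)} If the pairs $S_n$ are bounded below or above, $d(S_n)\to0$ and $\mu_{S_n}([-R,R])\to0$ for all $R$, then $\dist(P(\theta)\oplus S_n,P(\theta))\to0$.
\end{lemma}
\proof We first pass to an algebra on which the trace is bounded. Fix $R>0$. For $j\geq0$ choose a continuous $f_j:\Ri\to[0,1]$ equal to $1$ for $|\lambda|\leq R+j$ and to $0$ for $|\lambda|\geq R+j+1$. Choose non-zero projections $e_j\in\cq$, with $e_0=1$, and an integer $M$ such that
\[
\sum_j\theta(f_{j+1}(L))\tr(e_j)<M\;.
\]
Let $C$ be the hereditary subalgebra of $B\otimes\cq$ generated by $a=\sum_j2^{-j}f_j(L)\otimes e_j$. It is full, so it is nuclear and satisfies the UCT. By the rank of an element we mean the trace of its support projection. Rank is subadditive, so $a$ has rank less than $M$. Hence $M^{-1}\theta\otimes\tr$ extends from $C$ to a faithful tracial state on the unitization $\widetilde C$, and this state vanishes on $K_0(C)$.

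By (S) there is a trace-preserving homomorphism $C\to M_M(\cq)$. Brown's isomorphism $B\otimes\cq\otimes\ck\cong C\otimes\ck$ \cite{Br} comes from an isomorphism of Hilbert modules and preserves traces. We obtain $\psi:B\to\cq^s$ with $\Tr\circ\psi=\theta$. The hereditary subalgebra generated by $\psi(B)$ has unbounded trace, so it is isomorphic to $\cq^s$ by a trace-preserving map. We may thus assume that $\psi$ is non-degenerate. Its extension to multipliers gives $P(\theta)$.

Now let $P_n=(\pi_n,H_n)$ be one of the sequences $P(\theta_n)$, $P(\theta)\oplus S_n$ or $P(\theta)$. As $d(P_n)\to0$ the contractions
\[
\sigma_n(f)=\int_\Ri dt\,\pi_n(f(t))e^{itH_n}\;,\qquad f\in L_1(\Ri,A)\;,
\]
asymptotically preserve products and adjoints (compare \cite{BKR}, proof of Proposition~2.6). They define a homomorphism $\Psi:B\otimes\cq\to(\cq^s\otimes\cq)_\cu$ sending $xg(L)\otimes y$ to $(\pi_n(x)g(H_n)\otimes y)$.

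Truncating the series for $a$ at an index which tends to infinity sufficiently slowly, we represent $\Psi(a)$ by elements of rank less than $M$. After conjugation by unitaries we may therefore assume that $\Psi(C)\subset M_M(\cq\otimes\cq)_\cu\cong\cq_\cu$. The elements $f_i(L)xg(L)f_j(L)\otimes e_iye_j$ span a dense subspace of $C$. Their images have evident representing sequences of bounded rank, whose traces converge to the value of $\theta\otimes\tr$. Two representing sequences of bounded rank have the same limiting trace. Hence $\Psi|_C$ preserves the trace.

Next we show that $\Psi|_C$ vanishes on $K_0$. An element of $K_0(\cq_\cu)$ is determined by the sequence of traces of its representatives, and $K_0(C)=K_0(B)\otimes{\bf Q}$. It thus suffices to consider a projection in $M_k(\widetilde B)$ with scalar part $e$, approximated by a self-adjoint element $e+f$ with $f\in M_k(L_1(\Ri,A))$. We must show that for large $n$ the projection near $e+\sigma_n(f)$ has the same class as $e$. For a summand $P(\theta')$ this holds since $\theta'$ vanishes on $K_0(B)$. For the summand $S_n$, replace $S_n$ by $S_n+q$. The resulting elements are close to projections uniformly in $q$, since $d(S_n+q_n)\to0$ for every sequence $(q_n)$. They depend continuously on $q$, and they tend to $e$ as $q\to\infty$ or as $q\to-\infty$. This proves the claim.

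By (S) the unital extensions to $\widetilde C$ of the maps $\Psi|_C$ for the three sequences are unitarily equivalent. If $R$ is large then all $xg(L)\otimes1$ with $(x,g)\in F\times G$ are close to $C$. Moreover there are isomorphisms $\cq^s\otimes\cq\to\cq^s$ taking $b\otimes1$ close to $b$ on any given compact set. Since $R$ and $\cu$ are arbitrary, (i) and (ii) follow.\eop

For rational $c>0$ let $cP$ be the image of $P$ under a fixed automorphism of $\cq^s$ which multiplies the trace by $c$. This operation preserves $d$, $\dist$ and direct sums. By Lemma~\ref{lkms} one has, up to distance zero,
\begin{equation}
P(\theta)\oplus P(\theta')=P(\theta+\theta')\;,\quad cP(\theta)=P(c\theta)\;,\quad P(r\theta_{\beta,\omega})-q=P(re^{\beta q}\theta_{\beta,\omega})\label{e7}
\end{equation}
for $r>0$ and $q\in\Ri$. By continuity $\dist(P(r\theta),P(r\theta'))$ is independent of $r>0$.

The next lemma supplies the lower end of a chain. Its essential feature is the exponential bound.

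\begin{lemma}\label{lend}
Let $\theta\in\Theta$ and $\eta>0$. There is a pair $S$ which is bounded below and satisfies
\[
d(S)<\eta\;,\qquad\dist(S,P(\theta)\oplus\chi)<\eta\;,\qquad\mu_S((-\infty,E])\leq c_0e^{\kappa E}\quad(E\in\Ri)
\]
for some continuous $\chi:F\times G\to\cq^s$ and some $c_0,\kappa>0$.
\end{lemma}
\proof Let $\Omega=\{xg(L):x\in F,g\in G\}$ and let $\psi:B\to\cq^s$ correspond to $P(\theta)$. Composing $\psi$ with the expectation onto a large matrix subalgebra $M_k\subset\cq^s$ gives a completely positive contraction $\varphi$ which is close to $\psi$, and almost multiplicative, on $\Omega\cup\Omega^*$.

A limit of $\beta$-KMS states as $\beta\to\infty$ is a ground state, and its representation is covariant with a positive Hamiltonian (see \cite{BR2}, Propositions~5.3.19 and~5.3.23). The rational translates of this representation under $\hat\alpha$ form a faithful family for $B$. Apply the matrix form of Glimm's lemma (see \cite{BO}, Proposition~1.7.1) to their direct sum, taken with infinite multiplicity, and retain finitely many summands. We get a covariant representation $(\pi,H)$ on a separable infinite-dimensional space $\ch$, with $H$ bounded below, and an isometry $v:\Ci^k\to\ch$ which compresses the integrated form $\Pi$ approximately to $\varphi$ on any prescribed compact set. Almost multiplicativity then gives
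\begin{equation}
\Pi(b)v\approx v\varphi(b)\;,\qquad\Pi(b)^*v\approx v\varphi(b)^*\qquad(b\in\Omega)\label{e8}
\end{equation}
with errors as small as we wish.

There is a finite set $Y=Y^*$ of elements of compact $\alpha$-spectrum such that, for all small $\nu>0$, the bounds
\begin{equation}
\|[iH',\pi(y)]-\pi(\delta(y))\|\leq4\nu\|y\|\qquad(y\in Y)\label{e9}
\end{equation}
on a self-adjoint operator $H'$ imply $d(\pi,H')<\eta$. To see this approximate $F$ by finitely many elements of compact spectrum. Approximate their orbits over $[-1,1]$ by piecewise linear paths $y(t)$ with $\|y'(t)-\delta(y(t))\|$ small, let $Y$ contain the vertices, and differentiate $\Ad e^{-itH'}(\pi(y(t)))$.

Put $H_\nu=\nu\lfloor H/\nu\rfloor$, with eigenprojections $p_l$, and choose an orthonormal basis $\xi_0,\xi_1,\ldots$ of eigenvectors. Let $V_0=\Ci\xi_0$. Let $V_{j+1}$ be spanned by $V_j$, $\xi_{j+1}$ and all $p_l\pi(y)V_j$ with $y\in Y$. Each $V_j$ is spanned by eigenvectors, and $p_l\pi(y)p_{l'}=0$ when $|l-l'|$ is large. So $\dim V_j$ grows at most exponentially. Let $K=j$ on $V_j\ominus V_{j-1}$ and set
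\[
H'=H_\nu+\nu(K-m)_+\;.
\]
The two terms commute, so $H'$ is self-adjoint with core $\bigcup V_j$. It is bounded below and its eigenvalue counting function is finite and grows at most exponentially. Each $\pi(y)$, $y\in Y$, is tridiagonal with respect to $K$. Hence $\|[(K-m)_+,\pi(y)]\|\leq2\|y\|$ and (\ref{e9}) holds.

As $m\to\infty$ one has $g(H')\to g(H_\nu)$ strongly. So for small $\nu$ and large $m$ the relations (\ref{e8}) persist with $\Pi(xg(L))$ replaced by $\pi(x)g(H')$. Thus $\varphi$ is approximately a direct summand of the latter function. Take $S=c(\pi\otimes1,H'\otimes1)$ over $\ck(\ch)\otimes\cq$, where $c$ is the trace of a minimal projection of $M_k$.\eop

\noindent{\bf Proof of Theorem \ref{tmf}}\hspace{8pt}Fix $\tau\in T_\alpha$ and put $\theta_0=\theta_{0,\tau}$. Given $\varepsilon'>0$ take $\ell$ and $\varepsilon$ from Lemma~\ref{lglue}.

First, any two pairs of the form $P(c\theta_{\beta,\omega})$ are joined by an $\varepsilon$-chain. Indeed, by Lemma~\ref{lkms}(i) and connectedness, two points of $\Sigma$ are joined by a finite sequence $(\beta_j,\omega_j)$ for which consecutive pairs $P(\theta_{\beta_j,\omega_j})$ are at distance less than $\varepsilon$. We may require that the intermediate $\beta_j$ take both signs. By (\ref{e7}),
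\[
P(c_j\theta_{\beta_j,\omega_j})\to P(c_{j+1}\theta_{\beta_{j+1},\omega_{j+1}})\;,\qquad c_{j+1}=c_je^{\beta_jq_j}\;,
\]
for any $q_j\geq1/\varepsilon$, and $\sum\beta_jq_j$ can be given any real value.

Secondly, we construct the lower end. By Lemma~\ref{lkms}(ii) there are $0<\eta<\varepsilon/4$ and $R$ such that
\begin{equation}
\dist(P(\theta_0)\oplus S_0,P(\theta_0))<\varepsilon/4\label{e10}
\end{equation}
whenever $S_0$ is bounded below or above, $d(S_0)<\eta$ and $\mu_{S_0}([-R,R])<\eta$. Take $S$, $c_0$ and $\kappa$ from Lemma~\ref{lend} for $\theta_0$ and $\eta$. Now choose $\beta>\kappa$ and a $\beta$-KMS state $\omega$, and put $\theta_1=\theta_{\beta,\omega}$. For a small rational $s>0$,
\[
\dist(P(\theta_0+s\theta_1),P(\theta_0))<\varepsilon/4\;,\qquad\dist(P(\theta_1+s\theta_0),P(\theta_1))<\varepsilon/4\;.
\]
The first bound gives $\dist(S,S\oplus P(s\theta_1))<2\eta+\varepsilon/4<\varepsilon$. If $c=se^{\beta q}$ is rational the second gives
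\[
\dist((S-q)\oplus P(c\theta_1),P(c\theta_1))\leq\varepsilon/2+\dist((S-q)\oplus P(cs\theta_0),P(cs\theta_0))\;.
\]
But $S_0=(cs)^{-1}(S-q)$ satisfies
\[
\mu_{S_0}([-R,R])\leq c_0s^{-2}e^{\kappa R}e^{-(\beta-\kappa)q}\;.
\]
So for large $q$ the last distance is less than $\varepsilon/4$, by (\ref{e10}). We obtain
\[
S+1/\varepsilon\;\to\;S\oplus P(s\theta_1)\;\to\;P(c\theta_1)\;.
\]

Thirdly, the same argument with the sign of the energy reversed starts from a ceiling state. It gives a pair $S'$ which is bounded above, a trace $\theta_2=\theta_{\beta',\omega'}$ with $\beta'<0$ and a chain
\[
P(c'\theta_2)+1/\varepsilon\;\to\;(S'\oplus P(s'\theta_2))+q'\;\to\;S'\;.
\]

Hence there is an $\varepsilon$-chain from $S+1/\varepsilon$ to $S'$ passing through $P(\theta_0)$. Insert a link $P(\theta_0)\to P(\theta_0)$, whose step $q_j$ may be arbitrarily large, and apply Lemma~\ref{lglue}. In (\ref{e4}) take $\int f_j\geq q_j-2\ell-1$, $\int g_j\leq q_j+2\ell+1$ and $f_i=0$ for $i\neq j$. The other $g_i(H_i)$ can be given finite traces independent of $q_j$. Then (\ref{e6}) shows that
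\[
\Tr(p\pi(x)p)=q_j\tau(x)+O(\|x\|)
\]
as $q_j\to\infty$. So $p\neq0$, the corner of $p$ is isomorphic to $\cq$, and the normalized trace of $p\pi(\cdot)p$ is as close to $\tau$ as we wish. Letting $\varepsilon'\to0$ gives the $\varphi_n$.

Finally compose $\varphi_n$ with the expectation onto a large matrix subalgebra which almost contains a Hamiltonian for it. This gives an equivariant unital homomorphism into $\prod M_{k_n}/\bigoplus M_{k_n}$. It is injective because $A$ is simple.\eop

\section{Absorption and interpolation}

In this section we develop two ways of making new Hamiltonians from old ones. Neither uses KMS states. If $\gamma$ is a flow and $k=k^*$, let $\gamma^k$ be the flow whose generator is perturbed by $\ad ik$. Then $\gamma_t^k=\Ad u_t\circ\gamma_t$, where $u_t$ is the Dyson series in the $\gamma_s(k)$ (see \cite{BR2}, Proposition~5.4.1). A homomorphism is called full if the image of each non-zero element generates the codomain as an ideal.

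The first result states that enough copies of an almost equivariant map absorb a map with no dynamics. It may be viewed as a concrete form of Connes' Thom isomorphism \cite{C81}.

\begin{prop}\label{pabs}
Let $A$ be nuclear. For each $\varepsilon>0$ there is an $\eta>0$ with the following property. Let $\gamma$ be a flow on a unital $C^*$-algebra $E$ and let $\iota,\rho:A\to E$ be homomorphisms. Suppose that $\rho$ is full, that $\gamma$ fixes $\rho(1)$ and each element of $\iota(A)$, and that $\|\gamma_t\rho(x)-\rho\alpha_t(x)\|<\eta$ for $x\in F$, $|t|\leq1$.

Then there are $N$ and $k=k^*\in\Delta(1)M_{N+1}(E)\Delta(1)$, where $\Delta=\iota\oplus\rho^{\oplus N}$, such that
\[
\max_{x\in F,\,|t|\leq1}\|\gamma_t^k\Delta(x)-\Delta\alpha_t(x)\|<\varepsilon\;.
\]
\end{prop}
\proof Let $F_1=\{\alpha_t(x):x\in F,|t|\leq1\}$. Fix a smooth real function $f$ supported in $[-1,1]$ with $\sum_{j\in\Zi}f(s-j)^2=1$. Take $T$ large. Then take $\eta$ so small that $\gamma_r\rho\alpha_{-r}(x)\approx\rho(x)$ for $x\in F_1$ and $|r|\leq T$.

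Since $A$ is nuclear and $\rho$ is full, each completely positive map $A\to E$ is a pointwise limit of maps $\sum_ib_i^*\rho(\cdot)b_i$ (see \cite{Ga}, Theorem~3.3). Apply this to the homomorphism $\iota\alpha_{jT}$ and normalize. One obtains a finite column $v_j$ over $\rho(1)E\iota(1)$ with
\[
v_j^*v_j=\iota(1)\;,\qquad\rho(y)v_j\approx v_j\iota(\alpha_{jT}(y))
\]
for $y\in\alpha_r(F_1)$, $|r|\leq T$, uniformly in $j$. Here and below $\rho$ acts diagonally.

Consider the Hilbert modules $\ce_0=\iota(1)E$ and $\ce_1=L_2(\Ri)\otimes\ell_2\otimes\rho(1)E$. Stacking the columns defines an adjointable isometry $V:L_2(\Ri)\otimes\ce_0\to\ce_1$, namely multiplication by
\[
V(s)=\big(f(s/T-j)\,\gamma_{jT-s}(v_j)\big)_{j\in\Zi}\;.
\]
Let $\pi(x)$ be multiplication by $s\mapsto\iota(\alpha_s(x))$ on $L_2(\Ri)\otimes\ce_0$. For $|s-jT|\leq T$ and $x\in F_1$,
\[
\rho(x)\gamma_{jT-s}(v_j)\approx\gamma_{jT-s}\big(\rho(\alpha_{s-jT}(x))v_j\big)\approx\gamma_{jT-s}(v_j)\iota(\alpha_s(x))\;.
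\]
Hence $\rho(x)V\approx V\pi(x)$. Let $(e^{itP}\xi)(s)=\xi(s+t)$. Let $\Gamma_t$ act as $\gamma_t$ on $\ce_0$ and as $e^{itP}\otimes\gamma_t$ on the other two modules. Write $Y'$ for the norm derivative of $\Gamma_tY\Gamma_{-t}$ at $t=0$. The operator $\Gamma_tV\Gamma_{-t}$ is obtained from $V$ by replacing $f(s/T-j)$ with $f((s+t)/T-j)$. So $\|V'\|=O(1/T)$.

Let $\xi_0,\xi_1,\ldots$ be the Hermite basis of $L_2(\Ri)$, scaled to width $w$, and let $S\xi_n=\xi_{n+1}$. The commutators of $S$ with the creation and annihilation operators are weighted shifts or diagonal operators with weights tending to zero. Hence $[P,S]$ is compact, and $\|[X,S]\|=O(w)$ for the position operator $X$. Smoothing $r\mapsto e^{irX}Se^{-irX}$ shows that $S$ is within $O(w^{1/2})$ of an operator which is tridiagonal for the partition of $\Ri$ into intervals of length $w^{1/2}$. The functions $s\mapsto\iota(\alpha_s(x))$, $x\in F_1$, are uniformly equicontinuous. So for small $w$ they almost commute with $S$, and they are almost constant where $\xi_0$ is concentrated. The unitary
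\[
W:\ce_0\oplus(L_2(\Ri)\otimes\ce_0)\to L_2(\Ri)\otimes\ce_0\;,\qquad W(a\oplus\zeta)=\xi_0\otimes a+S\zeta\;,
\]
therefore satisfies $\pi(x)W\approx W(\iota(x)\oplus\pi(x))$, and $W'$ is compact.

Now define a unitary $U:\ce_0\oplus\ce_1\to\ce_1$ by
\[
U(a\oplus\zeta)=VW(a\oplus V^*\zeta)+(1-VV^*)\zeta\;.
\]
Then $U^*\rho(x)U\approx\iota(x)\oplus\rho(x)$ for $x\in F_1$. By the product rule the self-adjoint operator $k_0=-iU^*U'$ is within $O(1/T)$ of a compact operator, independently of $w$. The group $\Ad(U^*\Gamma_tU)$ is the perturbation of $\Ad\Gamma_t$ by $k_0$, and it sends $U^*\rho(x)U$ to $U^*\gamma_t(\rho(x))U$. So $\iota\oplus\rho$ is almost equivariant for this group, for $x\in F$ and $|t|\leq1$.

Finally change $P\otimes1$ by an operator of small norm so that it has an orthonormal basis of eigenvectors in $L_2(\Ri)\otimes\ell_2$. Replace $k_0$ by a nearby self-adjoint operator supported on $\ce_0$ and the first $N$ eigenvectors. These changes have little effect for $|t|\leq1$. The finite block is now invariant, and on it the group has the form $\gamma^k$.\eop

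A convex combination of two good Hamiltonians need not be good. But one can apply them in succession, and a time-dependent Hamiltonian becomes autonomous when a clock is adjoined, as in Howland's method \cite{Ho}. We use a finite-dimensional clock.

\begin{prop}\label{pint}
For each $\varepsilon>0$ there is an $\eta>0$ with the following property. For each $M$ and all sufficiently large $n$ there are continuous paths $b_r,c_r\in(M_n)_{sa}$, $r\in[0,1]$, with $b_0=b_1=c_0=0$ and $c_1=1$ such that
\begin{equation}
d\big(\varphi\otimes1,\;h_0\otimes(1-c_r)+h_1\otimes c_r+1\otimes b_r\big)\leq\varepsilon\label{e11}
\end{equation}
for all $r$, all linear contractions $\varphi:A\to E$ and all $h_0,h_1\in E_{sa}$ with $\|h_i\|\leq M$ and $d(\varphi,h_i)\leq\eta$.
\end{prop}
\proof Choose $\eta$ so small that $\|\Ad u(\varphi(x))-\varphi(\alpha_t(x))\|\leq\varepsilon/3$ for $x\in F$ whenever
\begin{equation}
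u=e^{it_1h_{i_1}}e^{it_2h_{i_2}}e^{it_3h_{i_3}}\;,\qquad|t_j|\leq1\;,\quad t=t_1+t_2+t_3\;.\label{e12}
\end{equation}
Put $g_r(y)=3\cos y+10r-5$. Then $g_0\leq-2$, $g_1\geq2$, and $|g_r|$ exceeds $2$ somewhere for each $r$. Hence
\[
a_r=1-2\pi(|g_r|-2)_+\Big/\int_0^{2\pi}(|g_r|-2)_+
\]
is continuous in $(r,y)$, has mean zero, and equals $1$ where $|g_r|\leq2$. Let $0<\nu<1$ and let $\chi:\Ri\to[0,1]$ be continuous, $0$ on $(-\infty,-\nu]$ and $1$ on $[\nu,\infty)$. For $(y,z)\in\Ti^2$ define
\[
c(t)=\chi\big(g_r(y)+\cos(z+ta_r(y))\big)\;,
\]
and let $u_t$ solve
\begin{equation}
\dot u_t=iu_t\big(h_0(1-c(t))+h_1c(t)\big)\;,\qquad u_0=1\;.\label{e13}
\end{equation}
If $|g_r(y)|\geq2$ then $c(t)$ is constantly $0$ or $1$. Otherwise the argument of $\chi$ is $g_r(y)+\cos(z+t)$. On a unit interval this has at most two zeros, and it lies in $[-\nu,\nu]$ on a set of measure $O(\nu^{1/2})$. So we can fix $\nu$, depending on $M$, such that $u_t$ is always within $\varepsilon/6$ of a product (\ref{e12}) when $|t|\leq1$. Then $\Ad u_t$ implements $\alpha_t$ on $\varphi(F)$ to within $2\varepsilon/3$.

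Let $Y\in M_n$ be diagonal with entries $2\pi j/n$ and let $Z$ be the cyclic shift. Let $\tilde a_r(y)=\int_0^ya_r$, which is periodic, and set
\[
b_r=(n/2\pi)\,\tilde a_r(Y)\;,\qquad c_r=\chi\big(g_r(Y)+(Z+Z^*)/2\big)\;.
\]
Then $c_0=0$ and $c_1=1$. As $n\to\infty$ the unitaries $e^{iY}$ and $Z$ asymptotically commute, and
\[
\|\Ad e^{itb_r}(Z)-Ze^{ita_r(Y)}\|\to0
\]
uniformly in $r$ and $|t|\leq1$. If $h$ is the Hamiltonian in (\ref{e11}) then $e^{ith}(1\otimes e^{-itb_r})$ solves (\ref{e13}) with $\Ad e^{itb_r}(c_r)$ in place of $c(t)$. It acts on $\varphi(A)\otimes1$ in the same way as $e^{ith}$.

Suppose that (\ref{e11}) fails for infinitely many $n$, with algebras $E_n$. Pass to the ultraproduct along these $n$, in which the parameters $r$, $t$ and $x\in F$ converge. The unitaries $e^{iY}$ and $Z$ define a homomorphism $C(\Ti^2,\prod_\cu E_n)\to\prod_\cu E_n\otimes M_n$. The Dyson series converge uniformly, so this homomorphism takes the classical solution of (\ref{e13}) to the sequence of matrix solutions. The limiting error is thus at most $2\varepsilon/3$, a contradiction.

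At $r=0$ and $r=1$ the term $1\otimes b_r$ has no effect on (\ref{e11}). So we may prolong the paths by contracting $b_0$ and $b_1$ linearly to zero.\eop

For coprime $k$ and $l$ let $Z_{k,l}$ be the algebra of continuous paths in $M_k\otimes M_l$ from $M_k\otimes1$ to $1\otimes M_l$. It embeds unitally in $\cz$ (see \cite{JS}, \cite{Ro}). If $A\cong A\otimes\cz$ there are isomorphisms $A\otimes\cz\to A$ taking $x\otimes1$ close to $x$ on any given compact set (see \cite{TW}, Theorem~2.2). Let $\iota_m:A\to A\otimes M_m$ be the map $x\mapsto x\otimes1$.

\begin{cor}\label{cdesc}
Let $A$ be simple, nuclear and $\cz$-stable. If $\inf_md(\iota_m)=0$ then $\alpha$ is approximately inner.
\end{cor}
\proof Choose $m\geq2$ and $h_0$ with $d(\iota_m,h_0)$ small. Apply Proposition~\ref{pabs} with $E=M_{1+m}(A)$, $\gamma_t=\Ad e^{it(0\oplus h_0)}$, $\iota=\id\oplus0$ and $\rho=0\oplus\iota_m$. This gives $h_1$ with $d(\iota_l,h_1)$ small, where $l=1+Nm$. Now apply Proposition~\ref{pint} to $h_0,h_1\in A\otimes M_m\otimes M_l$, with $n$ a power of $m$. The resulting path is a Hamiltonian in $A\otimes Z_{mn,l}\subset A\otimes\cz$ which almost implements $\alpha$ on $F\otimes1$. Transfer it to $A$ by one of the above isomorphisms.\eop

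\begin{cor}\label{ccont}
Each approximately inner flow on a unital separable $\cz$-stable $C^*$-algebra is continuously approximately inner.
\end{cor}
\proof It suffices to join any $h_0,h_1\in A_{sa}$ with $d(\id,h_i)$ small enough by a path on which $d$ is small. For large $n$ Proposition~\ref{pint} gives such paths in $A\otimes M_n$ and in $A\otimes M_{n+1}$. Regard them as two Hamiltonians in $C([0,1],A\otimes M_n\otimes M_{n+1})$ and apply the proposition again, with matrix size $n^j$. The result is a path in $A\otimes Z_{n^{j+1},n+1}\subset A\otimes\cz$ from $h_0\otimes1+1\otimes b$ to $h_1\otimes1+1\otimes b$. Contract $b$ to zero at both ends. Transfer the path to $A$ by an isomorphism which almost fixes $h_0$, $h_1$ and the $\alpha_t(F)$, $|t|\leq1$, and close the two small gaps by line segments.\eop

\section{UHF and classifiable algebras}

We can now characterize approximate innerness.

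\begin{thm}\label{tmain}
Let $\alpha$ be a flow on a unital, simple, separable, nuclear, $\cz$-stable $C^*$-algebra $A$.

{\rm(i)} Suppose that $A$ has a tracial state and satisfies the UCT. Then $\alpha$ is approximately inner if and only if it has a $\beta$-KMS state for every $\beta\in\Ri$ and each tracial state satisfies $(\ref{e2})$.

{\rm(ii)} Suppose that $A$ has no tracial state. Then $\alpha$ is approximately inner if and only if it has a ground state and a ceiling state.
\end{thm}
\proof The states in question exist for approximately inner flows by \cite{PS}. Moreover (\ref{e1}) implies that $\delta$ is the graph limit of the $\ad ih_n$ (see \cite{BR1}, Theorem~3.1.28). So for $u$ as in (\ref{e2}) there are invertible $u_n\to u$ with $[ih_n,u_n]\to\delta(u)$. Each trace vanishes on $u_n^{-1}[ih_n,u_n]$, and (\ref{e2}) follows. Thus the conditions are necessary.

Assume the conditions of (i). We first show that every good matrix approximation of $A$ admits a Hamiltonian, with a uniform bound on its norm.

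\begin{lemma}\label{lbound}
For each $\eta>0$ there is an $M$ with the following property. If $\psi:A\to\cq$ is unital and completely positive and $\|\psi(xy)-\psi(x)\psi(y)\|<1/M$ for $x,y\in F$, then $d(\psi,h)<\eta$ for some $h\in\cq_{sa}$ with $\|h\|\leq M$.
\end{lemma}
\proof A sequence of counterexamples would define a unital homomorphism $\Phi$ from $A$ into $E=\cq_\cu$ with $d(\Phi)\geq\eta$, since elements of $E$ lift to bounded sequences. We show that in fact $d(\Phi)=0$.

Let $\varepsilon>0$. Apply Proposition~\ref{pabs} to $A\otimes A$ with $\gamma=\id\otimes\alpha$, $\iota(x)=x\otimes1$ and $\rho(x)=1\otimes x$, obtaining $N$, $\Delta$ and $k$. The trace $\tau=\tr\circ\Phi$ lies in $T_\alpha$. Take $\varphi_n:A\to\cq\subset E$ from Theorem~\ref{tmf} and $h_n\in\cq$ with $d(\varphi_n,h_n)\to0$. The $\varphi_n$ define a homomorphism $\Psi:A\to E_\cu$. We also regard $\Phi$ as a map into $E_\cu$, by constant sequences.

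Now $E_\cu$ is the ultrapower of $\cq$ for the product ultrafilter on $\Ni^2$, so (S) applies to it. There is thus a unital homomorphism $J:A\to E_\cu$ with trace $\tau$ and
\[
J_*=(N+1)\Phi_*-N\Psi_*
\]
on $K_0(A)$. By nuclearity it lifts to unital completely positive maps $j_n:A\to E$. An isomorphism $M_{N+1}(\cq\otimes\cq)\cong\cq$ induces a unital homomorphism $\mu:M_{N+1}(E\otimes\cq)\to E$. Put
\[
\Lambda_n=\mu\circ(\id\otimes j_n\otimes\varphi_n):M_{N+1}(A\otimes A)\to E\;.
\]
Along $\cu$ these maps are asymptotically multiplicative. They asymptotically intertwine $\gamma$ with the inner flows generated by $h_n'=\mu(1\otimes1\otimes h_n)$, uniformly for $|t|\leq1$. By the Dyson series they asymptotically intertwine $\gamma^k$ with the flows generated by $h_n'+\Lambda_n(k)$. Hence $\lim_\cu d(\Lambda_n\Delta)\leq\varepsilon$.

But the homomorphism $(\Lambda_n\Delta):A\to E_\cu$ has trace $\tau$ and induces $(J_*+N\Psi_*)/(N+1)=\Phi_*$. By (S) it is unitarily equivalent to $\Phi$. Lifting the unitary gives $d(\Phi)\leq\varepsilon$.\eop

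\noindent{\bf Proof of Theorem \ref{tmain} continued}\hspace{8pt}All traces on $A$ are quasidiagonal \cite{TWW}, so $A$ has decomposition rank at most one (\cite{CETWW}, Theorem~B). Thus $\id_A$ is the pointwise limit of compositions of completely positive contractions
\[
A\to F_n^0\oplus F_n^1\to A\;,
\]
where the $F_n^i$ are finite-dimensional and the second map has order zero on each $F_n^i$. The first maps can be taken asymptotically multiplicative (\cite{KW}, Proposition~5.1) and, after passing to corners, unital. Tensor with $\cq$ and put $\cf^i=\prod_\cu F_n^i\otimes\cq$. We obtain unital homomorphisms $\psi^i:A\to\cf^i$ and contractive order zero maps $\zeta^i:\cf^i\to(A\otimes\cq)_\cu$ such that
\[
\zeta^0\psi^0+\zeta^1\psi^1=\iota\;,\qquad\iota(x)=x\otimes1\;.
\]

Given $\varepsilon>0$ take $\eta$ from Proposition~\ref{pint} and then $M$ from Lemma~\ref{lbound}. Applying the lemma to each simple summand of $F_n^i\otimes\cq$ gives self-adjoint $k^i\in\cf^i$ with $\|k^i\|\leq M$ and $d(\psi^i,k^i)\leq\eta$.

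The range of an order zero map commutes with the image of the unit. So $e=\zeta^1(1)=1-\zeta^0(1)$ is central in the $C^*$-algebra $E$ generated by the two ranges. Put
\[
h_0=\max(1-e,1/3)^{-1}\zeta^0(k^0)\;,\qquad h_1=\max(e,1/3)^{-1}\zeta^1(k^1)\;.
\]
Let $\pi$ be an irreducible representation of $E$, with $\pi(e)=r$. The maps $\pi^0=(1-r)^{-1}\pi\zeta^0$ and $\pi^1=r^{-1}\pi\zeta^1$, when defined, are unital of order zero and hence homomorphisms. One has $\pi\iota=(1-r)\pi^0\psi^0+r\pi^1\psi^1$. Unitaries are extreme points of the unit ball, so $\pi^i\psi^i=\pi\iota$ whenever $\pi^i$ is defined. It follows that $\|\pi(h_i)\|\leq M$, that $d(\pi\iota,\pi(h_0))\leq\eta$ if $r\leq2/3$, and that $d(\pi\iota,\pi(h_1))\leq\eta$ if $r\geq1/3$.

Reparametrize the paths of Proposition~\ref{pint} to be constant on $[0,1/3]$ and on $[2/3,1]$, and substitute $e$ for the parameter. The element
\[
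h=(h_0\otimes1)(1-c_e)+(h_1\otimes1)c_e+b_e\in E\otimes M_n
\]
satisfies $d(\iota\otimes1,h)\leq\varepsilon$, since this holds in each irreducible representation. Lift $h$ to a bounded sequence in $A\otimes\cq\otimes M_n$ and approximate a suitable term by an element of some $A\otimes M_m$. This gives $d(\iota_m)<2\varepsilon$. Corollary~\ref{cdesc} completes the proof of~(i).

Now assume the conditions of (ii). Then $A$ is purely infinite \cite{Ro}. We use the facts that a unital separable nuclear algebra embeds unitally in $\co_2$, and that any two of its unital embeddings in $(\co_2)_\cu$ are unitarily equivalent (see \cite{KP} and \cite{Ga}, Section~3).

Let $\Pi_n$ be the representation of $B=A\times_\alpha\Ri$ obtained by summing the translates of a ground state representation by all rationals $q\geq-n$. Its Hamiltonian has spectrum $[-n,\infty)$, so $\Pi_n(B)$ is non-unital. Simplicity of $A$ gives $\|\Pi_n(b)\|\to\|b\|$. Embed $\Pi_n(B)$ in $\co_2$. It generates a non-unital hereditary subalgebra, which is isomorphic to $\co_2^s$ by \cite{Zh} and \cite{Br}. This defines pairs $S_n$ over $\co_2$ which are bounded below and have $d(S_n)=0$. A ceiling state similarly gives pairs $S_n'$ which are bounded above.

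Both sequences define embeddings of $B$ in $(\co_2^s)_\cu$. The algebra $\co_2^s$ has an approximate unit of projections, each unitarily equivalent to $1\otimes e_{11}$. So after conjugation both embeddings take values in $(\co_2\otimes e_{11})_\cu$. They extend to unital embeddings of $\widetilde B$ in $M_2(\co_2)_\cu\cong(\co_2)_\cu$, and these are unitarily equivalent. Hence $\lim_\cu\dist(S_n,S_n')=0$.

Apply Lemma~\ref{lglue} to the chains $S_n+1/\varepsilon\to S_n'$. By (\ref{e4}) the projection is non-zero when $n>\ell$, so its corner is isomorphic to $\co_2$. We obtain asymptotically multiplicative unital completely positive maps $\varphi_j:A\to\co_2$ with $d(\varphi_j)\to0$. By uniqueness again, a fixed unital embedding $\rho:A\to\co_2$ has $d(\rho)=0$.

Embed $\co_2$ non-unitally in $A$ and choose $h\in\co_2$ with $d(\rho,h)$ small. Apply Proposition~\ref{pabs} to $\id\oplus0$ and $0\oplus\rho$ in $M_2(A)$, with $\gamma_t=\Ad e^{it(0\oplus h)}$. For some $N$ the map $\Delta=\id\oplus\rho^{\oplus N}$, regarded as a unital map into its corner, has $d(\Delta)$ small. Since $\rho$ factors through $\co_2$, this map has the $KK$-class of $\id_A$. In particular $\Delta(1)$ is equivalent to $1$, so $\Delta$ is conjugate to a unital endomorphism of $A$. That endomorphism is approximately unitarily equivalent to $\id_A$ by the Kirchberg--Phillips uniqueness theorem (\cite{Ph}, Theorem~4.1.1). Hence $d(\id_A)\leq d(\Delta)$, and $d(\id_A)=0$.\eop

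If the trace is unique then (\ref{e2}) is automatic, because $T_\alpha\neq\emptyset$ by Theorem~\ref{tmf}.

\begin{cor}\label{cuhf}
Let $A$ be a UHF algebra or, more generally, a unital, simple, separable, nuclear, $\cz$-stable $C^*$-algebra which satisfies the UCT and has a unique tracial state. The following are equivalent for a flow $\alpha$ on $A$.

{\rm(i)} $\alpha$ is approximately inner.

{\rm(ii)} $\alpha$ is continuously approximately inner.

{\rm(iii)} $\alpha$ is an MF flow.

{\rm(iv)} $\alpha$ has a $\beta$-KMS state for every $\beta\in\Ri$.
\end{cor}
\proof Theorem~\ref{tmain} gives (i)$\Leftrightarrow$(iv), Corollary~\ref{ccont} gives (i)$\Leftrightarrow$(ii), and Theorem~\ref{tmf} gives (iv)$\Rightarrow$(iii). The implication (iii)$\Rightarrow$(iv) follows by taking limits of Gibbs states (\cite{K14}, Proposition~2.1).\eop

\begin{rem}\rm
The derivations $\ad ih_n$ constructed here converge to $\delta$ in the graph sense. We do not know whether they can be chosen to converge pointwise on a core. This question, raised in \cite{BKR}, is not settled by our arguments.
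\end{rem}

We conclude with an example in which the KMS states are much easier to find than the Hamiltonians.

\begin{exam}\rm
Let $A_0=\bigotimes_{\Zi^d}M_k$ with $k\geq2$, and let $\alpha$ be any approximately inner flow on $A_0$ which commutes with the translations. It extends to a flow $\bar\alpha$ on $A=A_0\times\Zi^d$ fixing the canonical unitaries. The algebra $A$ is simple and nuclear, satisfies the UCT and has a unique tracial state. It is $\cz$-stable by \cite{Sa}. For each $\beta$, averaging gives a translation invariant $\beta$-KMS state of $\alpha$. Its composition with the canonical expectation $A\to A_0$ is a $\beta$-KMS state of $\bar\alpha$. Hence $\bar\alpha$ is continuously approximately inner by Corollary~\ref{cuhf}.

For flows given by suitable potentials Kishimoto \cite{K14} proved that $\bar\alpha$ is approximately inner, using periodic boundary conditions and the Rohlin property. He obtained the continuous version when there is no interaction and left the general case undecided.\hfill$\Box$
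\end{exam}

\end{document}
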